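# The dynamical Manin–Mumford problem for the diagonal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize, in every dimension, the pairs of endomorphisms with a common polarization whose common preperiodic points are Zariski dense. The dynamical Manin–Mumford conjecture holds for the diagonal after passing to a forward image and a finite cover. The cover cannot be omitted, so the conjecture in the form given by Ghioca and Tucker is false. We also extend the Levin–Przytycki theorem on maps with the same equilibrium measure to all dimensions.

## 1. Introduction

Varieties are complex, projective and irreducible. An endomorphism $f$ of $X$ is *polarized* by an ample line bundle $L$, with degree $d\ge2$, if $f^*L\simeq L^{d}$. We write $\operatorname{Prep}(f)$, $T_f$ and $\mu_f$ for its set of preperiodic points, its Green current and its equilibrium measure.

A subvariety $Z$ is *special* if it is preperiodic, or if it lies in a subvariety $Y=f^n(Y)$ and is preperiodic under a polarized endomorphism of $Y$ commuting with $f^n|_Y$. The dynamical Manin–Mumford conjecture asserts that $Z$ is special whenever $Z\cap\operatorname{Prep}(f)$ is Zariski dense in $Z$. It was proposed by S.-W. Zhang, corrected in [GTZ], and put in this form by Ghioca and Tucker [GT]; see also [GaT].

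The basic case, in which the counterexamples of [GTZ] to the original version arose, is the diagonal $\Delta\subset X\times X$ under a product map $(f,g)$. We settle this case when $f$ and $g$ have a common polarization, as they always do on $\mathbb P^k$.

### Previous results

- The conjecture is known for abelian varieties and for $(\mathbb P^1)^n$ [Ray, GNY, GT], with a uniform version in [JY]. It is also known for regular polynomial endomorphisms of $\mathbb C^2$ under a condition at infinity [DFR], and for very general endomorphisms of $\mathbb P^k$ [F2].
- Yuan and Zhang [YZ] proved that if $\operatorname{Prep}(f)\cap\operatorname{Prep}(g)$ is Zariski dense, then $\operatorname{Prep}(f)=\operatorname{Prep}(g)$ and $\mu_f=\mu_g$. This does not yet give an algebraic relation between $f$ and $g$.
- On $\mathbb P^1$, Levin and Przytycki [LP] derived such a relation from $\mu_f=\mu_g$, for non-exceptional maps. Local versions are due to Dujardin–Favre–Gauthier [DFG] and Ji–Xie [JX]. Bianchi and He [BH] point out the need for a higher-dimensional local-to-global theorem.
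- Y. Zhang [Z1] proved the Levin–Przytycki theorem for regular polynomial endomorphisms of $\mathbb C^2$, when $f$ is not conjugate to a homogeneous map and is non-exceptional at infinity. He also treated general regular polynomial endomorphisms of $\mathbb C^k$.
- Commuting endomorphisms of $\mathbb P^k$ without a common iterate were described for multiplicatively independent degrees [DS] and for $k=2$ [K]. General endomorphisms have trivial centralizer [Z2].

### New results

Call $f$ *exceptional* if an iterate of $f$ lifts to an endomorphism $\tilde f$ of a normal finite cover $\pi:\tilde X\to X$, and there is a compact real torus $\mathbb T\subset\operatorname{Aut}(\tilde X)$ of positive dimension that preserves $\pi^*T_f$ and satisfies $\tilde f\,\mathbb T=\mathbb T\tilde f$. Covers may be ramified. On $\mathbb P^1$, the exceptional maps are the power, Chebyshev and Lattès maps.

**Theorem A.** *Let $f,g$ be endomorphisms of a normal variety $X$, polarized by the same line bundle with the same degree. Put $F=(f,g)$. The following are equivalent.*

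1. *$\operatorname{Prep}(f)\cap\operatorname{Prep}(g)$ is Zariski dense in $X$.*
2. *There are finite covers $X_1,X_2$ of $X$, a lift $\tilde F$ of an iterate of $F$ to $X_1\times X_2$, a polarized endomorphism $\tilde\Psi$ of $X_1\times X_2$ commuting with $\tilde F$, and a $\tilde\Psi$-invariant subvariety whose image in $X\times X$ is $F^n(\Delta)$ for some $n\ge0$.*

*If $f$ is not exceptional, these conditions hold if and only if $\Delta$ is preperiodic under $F$.*

**Theorem B.** *There are a smooth threefold $X$ and maps $f,g$ as in Theorem A, with $\operatorname{Prep}(f)=\operatorname{Prep}(g)$, such that no $F^n(\Delta)$, $n\geq0$, is special.*

Thus the conjecture of [GT] is false, and the covers in Theorem A are necessary.

**Theorem C.** *Let $f,g$ be polarized endomorphisms, of degrees $d,e$, of normal varieties $X,Y$ of the same dimension. Suppose that $f$ is not exceptional. Let $\Omega\subset X_{\rm reg}$ be a connected open set meeting $\operatorname{supp}\mu_f$, and let $\sigma:\Omega\to Y$ be holomorphic with $\sigma^*T_g=cT_f$, $c>0$. Then there are $a,b\ge1$ with $d^a=e^b$ such that the graph of $\sigma$ lies in a subvariety of dimension $\dim X$ that is preperiodic under $(f^a,g^b)$.*

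The hypothesis on $f$ is necessary; see §6.

**Corollary D.** *Let $f,g$ be endomorphisms of $\mathbb P^k$ of degrees at least $2$, with $f$ not exceptional. The following are equivalent:*

1. *$\mu_f=\mu_g$;*
2. *$\operatorname{Prep}(f)=\operatorname{Prep}(g)$;*
3. *$\Delta$ is preperiodic under $(f^a,g^b)$ for some $a,b\geq 1$.*

*Moreover, if $g$ commutes with $f$, then $f$ and $g$ have a common iterate.*

### Method

We start from the idea of Ji and Xie [JX], which builds on [L, LP]: renormalize a local symmetry as $g^m\circ\sigma\circ f^{-n}$, show that these maps form a normal family, prove that the family is finite, and algebraize the resulting identity.

Koebe's theorem, Levin's finiteness theorem and the Inou–Eremenko algebraization used there are one-dimensional. We obtain normality by lifting to the affine cone, as in [U]. We replace Levin's theorem by a description of all local symmetries of the Green current (§§3–4). Poincaré maps and their groups of polynomial symmetries were used for commuting maps in [DS]. We algebraize by a dynamical version of Siegel's argument [S] (§5). The proof of Theorem B, in §8, can be read independently.

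## 2. Normal families and Poincaré maps

Fix a normal variety $X$ of dimension $k\geq1$ and $f$ with $f^*L\simeq L^d$. We may assume that $L$ is very ample. Write $T=T_f$ and $\mu=\mu_f=T^k/(L^k)$.

On the punctured affine cone over $X$ there is a continuous function $\mathcal G$ with $\mathcal G(tx)=\mathcal G(x)+\log|t|$ such that
$$h^*T=dd^c(\mathcal G\circ\hat h)$$
for every holomorphic map $h$ to $X$ and every local lift $\hat h$. The function $\mathcal G-\log|\cdot|$ is bounded, and $f^*T=dT$. Neither $T$ nor $\mu$ charges pluripolar sets. If $h$ has rank less than $k$ everywhere, then $(h^*T)^k=0$. All potentials of pull-backs of $T$ are taken continuous.

**Lemma 1.** *Let $h_j$ be holomorphic maps from a ball to $X$. If the currents $h_j^*T$ have locally uniformly bounded potentials $v_j$, then $(h_j)$ is normal.*

*Proof.* Multiplying a lift by a nonvanishing holomorphic function, we can arrange that $\mathcal G\circ\hat h_j=v_j$. Then $|\hat h_j|$ is locally bounded above and away from zero. Apply Montel's theorem. ∎

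We use [DNT, Theorem 1.2 and Proposition 3.1], applied on a resolution of $X$. For every $a$ outside a countable union of proper subvarieties:

- the sets $f^{-n}(a)$ equidistribute towards $\mu$;
- some ball centred at $a$ carries, for each $n$, at least $d^{kn}/2$ inverse branches of $f^n$, and the diameters of their images tend uniformly to $0$.

**Lemma 2.** *Every open set $\Omega\subset X_{\rm reg}$ meeting $\operatorname{supp}\mu$ contains concentric coordinate balls $V'\Subset V$, with $\mu(V')>0$, that have the following properties. For some $c_0>0$ and all large $n$, there are at least $c_0d^{kn}$ inverse branches $\gamma:V\to V'$ of $f^n$. Given $x\in V$ and a proper analytic subset $E\subset V$, for all large $n$ one of these branches satisfies $\gamma(x)\notin E$.*

*Proof.* Choose $a\in\Omega\cap\operatorname{supp}\mu$ and a ball $V\Subset\Omega$ as above. Let $V'$ be a smaller concentric ball. Let $O_j$ be the open set of points near which $f^j$ has an inverse branch into $V'$. By equidistribution, $\mu(O_j)\to1$. Fix $j$ and an open set $O\Subset O_j$ with $\mu(O)>3/4$.

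For large $n$, at least $d^{kn}/4$ of the small branches on $V$ send $a$ into $O$. Each can be followed by a branch of $f^j$ into $V'$. This gives the count. If all these composites sent $x$ into $E$ for infinitely many $n$, a quarter of $f^{-n}(a)$ would accumulate on the compact $\mu$-null set $f^j(E\cap\overline{V'})$. This contradicts equidistribution. ∎

Replace $f$ by an iterate, so that $f$ itself has an inverse branch $\gamma_0:V\to V'$. This branch contracts $V$ to a repelling fixed point $p$ of $f$. The Poincaré–Dulac theorem gives a polynomial automorphism $\Lambda$ of $\mathbb C^k$ in normal form and a holomorphic map
$$\varphi:\mathbb C^k\to X,\qquad \varphi(0)=p,\qquad f\varphi=\varphi\Lambda,$$
with $\varphi$ locally biholomorphic at $0$ and $\Lambda^{-n}\to0$. The local inverse of $\varphi$ extends to $V$ as $\Lambda^j\varphi^{-1}\gamma_0^j$, for large $j$. So $\varphi$ identifies $V$ with a bounded domain $B\ni0$ such that $\Lambda^{-1}B\subset B$. Put
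$$S=\varphi^*T=dd^cu.$$
Then $\Lambda^*S=dS$, and $S^k$ charges every neighbourhood of $0$.

A *similarity* is a holomorphic map or germ $\sigma$, from $\mathbb C^k$ to $\mathbb C^k$, with $\sigma^*S=cS$ for some $c>0$. A point $z$ is a *model point* if there is an invertible similarity germ $(\mathbb C^k,0)\to(\mathbb C^k,z)$. By Lemma 2, the model points in $B$ lie in no proper analytic subset of $B$.

Let $\mathcal D$ be the set of holomorphic maps $\delta:B\to\mathbb C^k$ with $\varphi\delta=\varphi$. These maps are injective, preserve $S$ and have pairwise disjoint images. The set $\mathcal D$ is stable under $\delta\mapsto\Lambda\delta\Lambda^{-1}$. The maps $\Lambda^n\varphi^{-1}\gamma\varphi$ show that, for large $n$,
$$\#\{\delta\in\mathcal D:\delta(B)\subset\Lambda^nB\}\ge c_0d^{kn}.\tag{1}$$

**Lemma 3.** *Let $h_j$ be holomorphic maps from a ball to $\mathbb C^k$. Suppose that $h_j(x_0)$ is bounded for some $x_0$ and that the $h_j^*S$ have locally uniformly bounded potentials. Then $(h_j)$ is locally bounded.*

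*Proof.* Otherwise, after extraction, there are a closed ball $Q\ni x_0$ and a slowly growing sequence $n_j\to\infty$ with $\sup_Q|\Lambda^{-n_j}h_j|\to\infty$. By Lemma 1 we may assume that $\varphi\Lambda^{-n_j}h_j$ converges to a map $h$ with $h^*T=0$ and $h(x_0)=p$.

By Lemma 1 again, $(f^nh)$ is equicontinuous. Since $p$ is repelling, $h\equiv p$. But for large $j$ the connected set $\Lambda^{-n_j}h_j(Q)$ meets a fixed small sphere about $0$ on which $\varphi$ omits $p$. This is a contradiction. ∎

## 3. Local symmetries of the Green current

Give the coordinate $z_i$ the weight $w_i=\log|\lambda_i|>0$, where $\lambda_i$ is the corresponding eigenvalue of $d\Lambda(0)$. Let $\mathcal P_v$ be the space of weighted homogeneous polynomials of weight $v$. A map or vector field *has weight $w$* if its $i$-th component lies in $\mathcal P_{w_i+w}$ for all $i$. Only finitely many weights lie below any given bound.

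The map $\Lambda$ has weight $0$, and the eigenvalues of $\Lambda^*$ on $\mathcal P_v$ have modulus $e^v$. Thus $\Lambda^{\pm n}$ is the dilation $\operatorname{diag}(e^{\pm nw_i})$ composed with a weight-zero map whose coefficients grow at most polynomially in $n$. Write $A=\Lambda_*$ for the action on vector fields. Its eigenvalues in weight $w$ have modulus $e^{-w}$.

Let $\mathfrak g$ be the real Lie algebra of germs at $0$ of holomorphic vector fields whose real-time flows preserve $S$. Let $\mathfrak g_w$ be the space of its elements of weight $w$. Put
$$\mathfrak n=\bigoplus_{w<0}\mathfrak g_w,\qquad \mathfrak k=\mathfrak g_0.$$

**Lemma 4.** (a) *Each homogeneous component of an element of $\mathfrak g$ preserves $S$ on all of $\mathbb C^k$.*

(b) *Suppose that a germ $\tau=\mathrm{id}+\tau_w+(\text{higher weights})$ preserves $S$, where $w>0$ and $\tau_w\ne0$. Then $\mathfrak g_w\neq0$.*

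*Proof.* (a) Consider the elements of $\mathfrak g$ with no component of weight less than $w$. Their components of weight $w$ form a finite-dimensional $A$-invariant space. Choose a linear section $s$ of the projection onto this space.

For $\xi$ in this space, $A^{-n}\xi$ has size at most $e^{n(w+o(1))}$. On compact sets, $A^n$ shrinks a remainder of weights at least $w'>w$ by a factor $e^{-n(w'-o(1))}$. Hence $A^ns(A^{-n}\xi)\to\xi$ locally uniformly on $\mathbb C^k$, and so $\xi$ preserves $S$. Subtract $\xi$ and pass to the next weight.

(b) The same estimates give, on compact sets and for some $\varepsilon>0$,
$$\Lambda^n\tau\Lambda^{-n}=\mathrm{id}+A^n\tau_w+O(e^{-n(w+\varepsilon)}),\qquad |A^n\tau_w|=e^{-n(w+o(1))}.$$
Divide the identity $(\Lambda^n\tau\Lambda^{-n})^*S-S=0$ by $|A^n\tau_w|$ and pair it with a test form. In the limit, every cluster value of $A^n\tau_w/|A^n\tau_w|$ preserves $S$. ∎

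**Lemma 5.** *A similarity germ $\sigma$ fixing $0$ has no terms of negative weight. An entire similarity $\sigma$ has no terms of positive weight. In both cases the weight-zero part $\sigma_0$ is a polynomial automorphism, and a similarity on $\mathbb C^k$ with the same constant $c$.*

*Proof.* Let $\sigma_n=\Lambda^n\sigma\Lambda^{-n}$, where $n\to+\infty$ in the first case and $n\to-\infty$ in the second. By Lemma 3 this sequence is locally bounded on $\mathbb C^k$.

Decompose $\sigma^*$ into blocks $\mathcal P_v\to\mathcal P_{v+w}$, for $v\le\max w_i$. Conjugation acts linearly on each block, with eigenvalues of modulus $e^{-w}$. So the expanded blocks vanish and the contracted blocks tend to zero. The finitely many blocks with $w=0$ return simultaneously, arbitrarily close to their initial values. Indeed, a bounded orbit of a linear map with unimodular eigenvalues lies in a sum of eigenspaces.

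Thus $\sigma_0$ is a cluster value of $(\sigma_n)$, and $\sigma_0^*S=cS$. The Jacobian of $\sigma_0$ has weight zero, so it is constant. It is nonzero because $S^k\ne0$. The local inverse of $\sigma_0$ commutes with the dilations, so it is polynomial. ∎

Let $K$ be the group of weight-zero automorphisms preserving $S$. It is compact by Lemma 3, and its Lie algebra is $\mathfrak k$.

Let $N$ be the group of maps $\mathrm{id}+(\text{negative weights})$ preserving $S$. It is a closed subgroup of a unipotent group. It is connected, because conjugation by $\Lambda^{-1}$ contracts it. So $N=\exp\mathfrak n$, and $e^\eta z$ is polynomial in $\eta\in\mathfrak n$.

By Lemma 5, the entire self-maps of $\mathbb C^k$ preserving $S$ form the Lie group
$$G=N\rtimes K.$$

**Lemma 6.** *Let $\xi\in\mathfrak g$ be a polynomial field with a zero in $\mathbb C^k$. If $\operatorname{ad}\xi$ restricts to a nilpotent endomorphism of $\mathfrak n$, then $\xi=0$. In particular $N$ acts freely on $\mathbb C^k$, and $\mathfrak k$ acts faithfully on $\mathfrak n$.*

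*Proof.* Suppose first that the flow of $\xi$ is polynomial in time. It fixes a point, so its real orbits are bounded by Lemma 3. Hence it is constant. This settles the case $\xi\in\mathfrak n$, so $\dim\mathfrak n(z)=\dim\mathfrak n$ for every $z$.

Since $\mathfrak g(0)=\mathfrak n(0)$, the values at a model point $z$ of all germs of fields preserving $S$ form a space of dimension $\dim\mathfrak n$. This space is therefore $\mathfrak n(z)$. For general $\xi$, we can thus choose $\eta\in\mathfrak n$ with $(\xi-\eta)(z)=0$.

The Lie algebra $\mathfrak n+\mathbb R\xi$ is nilpotent. For small $t$, the Baker–Campbell–Hausdorff formula gives
$$e^{t\xi}z=e^{t\xi}e^{-t(\xi-\eta)}z=e^{\eta(t)}z,$$
where $\eta(t)\in\mathfrak n$ is polynomial in $t$, of degree bounded independently of $z$. So, for a fixed $m$, the polynomials $\xi^m(z_i)$ vanish at every model point. They vanish identically, and the flow of $\xi$ is polynomial in time. ∎

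We need a theorem of Morimoto [Mo]; see also [HM, §8]. Let $\mathfrak m=\bigoplus_{j<0}\mathfrak m_j$ be a finite-dimensional graded real Lie algebra generated by a Euclidean space $\mathfrak m_{-1}$. Let $\mathfrak m_0$ be the algebra of its graded derivations that are skew-symmetric on $\mathfrak m_{-1}$. Then the first Tanaka prolongation vanishes. That is, every linear map $P:\mathfrak m\to\mathfrak m\oplus\mathfrak m_0$ of degree one satisfying $P[x,y]=[Px,y]+[x,Py]$ is zero.

**Proposition 7.** *We have $\mathfrak g=\mathfrak n\oplus\mathfrak k$. Every similarity germ fixing $0$ is a weight-zero automorphism of $\mathbb C^k$.*

*Proof.* Suppose that $w>0$ is minimal with $\mathfrak g_w\ne0$. Consider the ideal $\mathfrak i=[\mathfrak g_w,\mathfrak g_{-w}]$ of $\mathfrak k$. Apply Morimoto's theorem to the algebra generated by $\mathfrak g_{-w}$, with a $K$-invariant metric, and to the map induced by $\operatorname{ad}a$ for $a\in\mathfrak g_w$. It gives
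$$[\mathfrak i,\mathfrak g_{-w}]=0.\tag{2}$$

We claim that $\mathfrak i=0$. Take $a\in\mathfrak g_w$ and $b\in\mathfrak g_{-w}$, and put $\kappa=[a,b]$. Identify these elements with their adjoint operators, and write $\operatorname{tr}_v$ for the trace on $\mathfrak g_v$. Since $K$ is compact,
$$0=\operatorname{tr}_v\kappa=\operatorname{tr}_v(ab)-\operatorname{tr}_{v+w}(ab).$$
As $\mathfrak g_v=0$ for $v\ll0$, we get $\operatorname{tr}_v(ab)=0$ for all $v$. This holds for all $a$ and $b$, so also for $[\kappa,a]$ and $b$.

Put $t_v=\operatorname{tr}_v(\kappa ab)$. Then $\operatorname{tr}_v(\kappa ba)=\operatorname{tr}_{v+w}(a\kappa b)=t_{v+w}$. Hence $\operatorname{tr}_v(\kappa^2)=t_v-t_{v+w}$. Summing over $v<0$ and using the minimality of $w$, we obtain
$$\operatorname{tr}(\kappa^2|_{\mathfrak n})=-t_0.$$
The operator $\kappa ab$ maps $\mathfrak k$ into $\mathfrak i$, and it kills $\mathfrak i$ by (2). So $t_0=0$. Since $\kappa$ is skew-symmetric, it acts trivially on $\mathfrak n$. Lemma 6 gives $\kappa=0$, which proves the claim.

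It follows that $[\mathfrak g_w,\mathfrak n]\subset\mathfrak n$. Elements of $\mathfrak g_w$ act nilpotently on $\mathfrak n$ and vanish at $0$, which contradicts Lemma 6. So $\mathfrak g$ has no positive weights.

Finally, if $\sigma$ is a similarity germ fixing $0$, then $\sigma_0^{-1}\sigma=\mathrm{id}$ by Lemmas 5 and 4(b). ∎

The next statement replaces Levin's theorem. Its proof adapts his rescaling argument.

**Proposition 8.** *Let $\sigma_j$ be similarities converging to the identity on a neighbourhood of $0$. For large $j$, we have $\sigma_j=\nu_j\rho_j$ with $\nu_j\in N$ and $\rho_j$ a weight-zero similarity.*

*Proof.* By Proposition 7, it suffices to show that $\sigma_j(0)\in N\cdot0$ for large $j$.

Let $E$ be a graded real complement of $\mathfrak n(0)$ in $\mathbb C^k$. The action map $N\times E\to\mathbb C^k$ is a local diffeomorphism at $(\mathrm{id},0)$ and is equivariant for the dilations. So it is a diffeomorphism. Thus $\Lambda$ acts on $N\backslash\mathbb C^k\simeq E$, and $\Lambda^{-n}\to0$ locally uniformly there.

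Suppose that, along a subsequence, the class of $\sigma_j(0)$ in $E$ is nonzero. Let $n_j\to\infty$ be the first time at which its $\Lambda$-orbit leaves the unit ball. Choose $\nu_j\in N$ so that $\nu_j\Lambda^{n_j}\sigma_j\Lambda^{-n_j}$ sends $0$ into $E$. These values lie in a compact subset of $E\setminus\{0\}$, and the similarity constants tend to $1$.

By Lemma 3, a subsequence converges to an entire map that preserves $S$ and sends $0$ outside $N\cdot0$. This contradicts $G=NK$. ∎

## 4. Periods and monodromy

A superscript $0$ denotes the identity component of a group. Let
$$\mathcal E=\{\psi:\mathbb C^k\to X\text{ holomorphic}:\psi^*T=S\}.$$
This space is compact by Lemma 1, and $G$ acts on it by precomposition.

**Lemma 9.** (a) *If $\psi_j\to\psi$ in $\mathcal E$, then $\psi_j=\psi\tau_j$ for large $j$, with $\tau_j\to\mathrm{id}$ in $G^0$. If also $\psi_j(0)=\psi(0)$, then $\tau_j\in K^0$ for large $j$.*

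(b) *The group $\Gamma=\{\nu\in N:\varphi\nu=\varphi\}$ is a cocompact lattice in $N$, and $\Lambda\Gamma\Lambda^{-1}\subset\Gamma$.*

*Proof.* (a) The map $\psi$ has generic rank $k$. So it is locally biholomorphic at some model point $\gamma(0)$, where $\gamma$ is an invertible similarity germ. By Proposition 8,
$$\gamma^{-1}\psi^{-1}\psi_j\gamma=e^{\xi_j},\qquad \xi_j\to0\text{ in }\mathfrak g.$$
The elements of $\mathfrak g$ are global fields, so $\gamma^*$ is an injective, hence bijective, endomorphism of $\mathfrak g$. Write $\xi_j=\gamma^*\xi_j'$. Then $\psi_j=\psi e^{\xi'_j}$ by analytic continuation.

The point $0$ is isolated in its $\psi$-fibre. Otherwise there would be a nonconstant disc $h$ through $0$ with $h^*S=0$, and the maps $\Lambda^nh$ would contradict Lemma 3. This proves the second assertion.

(b) By (a), the $G^0$-orbits in $\mathcal E$ are open, hence compact, and the orbit maps are open. The stabilizer of $\varphi$ is therefore cocompact in $G^0$. It is discrete because $\varphi$ is injective near $0$.

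Auslander's theorem [Au] says that a cocompact lattice in $N\rtimes C$, with $C\subset\operatorname{Aut}N$ compact, meets $N$ in a cocompact lattice. Since $K^0$ acts on $N$ with finite kernel, $\Gamma$ is a cocompact lattice. The inclusion follows from $f\varphi=\varphi\Lambda$. ∎

We use Malcev's theory freely [Ra, Chapter II]. In particular, the logarithms of a lattice in a simply connected nilpotent group generate a lattice in the Lie algebra, and so define a $\mathbb Q$-structure.

For $\delta\in\mathcal D$, the map $a_\delta=\delta^*$ is an automorphism of $\mathfrak g$. It preserves $\mathfrak n$, which is the nilradical by Lemma 6.

This automorphism integrates to $G^0$. Indeed, $\delta_*$ integrates on the simply connected group $N$. On $K^0$ it integrates to the injective homomorphism given by the germs $\delta\kappa\delta^{-1}$ at $\delta(0)$. The compact image meets $N$ trivially, so the resulting covering homomorphism $G^0\to G^0$ is injective.

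By analytic continuation from a neighbourhood of $(\mathrm{id},0)$,
$$\varphi\circ\tau\circ\delta=\varphi\circ a_\delta(\tau)\quad\text{on }B,\qquad\tau\in G^0.\tag{3}$$
In particular $a_\delta(\Gamma)=\Gamma$. Let $M$ be the group generated by the $a_\delta$. Since $a_{\Lambda\delta\Lambda^{-1}}=Aa_\delta A^{-1}$, we have $AMA^{-1}\subset M$.

**Lemma 10.** *The identity component $U$ of the Zariski closure of $M$ in $\mathrm{GL}(\mathfrak g)$ is unipotent. It acts trivially on $\mathfrak g/\mathfrak n$ and is normalized by $A$.*

*Proof.* For $\eta\in\mathfrak n$ and $x\in\mathbb C^k$, pull $S$ back to the unit disc by the complex flow $t\mapsto e^{t\eta}x$. Let $\|\eta\|_x$ be the infimum of $\sup|v|$ over the potentials $v$ of this pull-back. This quantity has three properties.

- It is continuous in $(\eta,x)$, vanishes for $\eta=0$, and satisfies $\|A\eta\|_{\Lambda x}=d\|\eta\|_x$.
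- If $|x|\le1$ and $\|\eta\|_x\le2$, then $|\eta|\le C$ for a fixed constant $C$. This follows from Lemma 3, Cauchy's estimate and the injectivity of $\eta\mapsto\eta(x)$.
- $\|\eta\|_{\delta(0)}=\|a_\delta\eta\|_0$, by (3) continued to complex time.

Call a sequence $(\eta_n)$ *admissible* if
$$\limsup_n d^{-n}\|\eta_n\|_x=\limsup_n\|A^{-n}\eta_n\|_{\Lambda^{-n}x}\le1.$$
By the first two properties, this implies $\limsup|A^{-n}\eta_n|\le C$, and the condition does not depend on $x$. It holds whenever $|A^{-n}\eta_n|\le\varepsilon$ for all $n$, where $\varepsilon>0$ is a fixed small constant. By the third property, each $a_\delta^{\pm1}$ preserves admissibility. Hence
$$\limsup_n\|A^{-n}aA^n|_{\mathfrak n}\|\le C/\varepsilon\qquad\text{for every }a\in M.$$
The spectral radius on $\mathfrak n$ is thus bounded on the group $M$. So all eigenvalues have modulus one.

The group $M$ preserves the lattice generated by $\log\Gamma$. By Kronecker's theorem these eigenvalues are roots of unity. The finite-index subgroup of elements congruent to the identity modulo $3$ is therefore unipotent on $\mathfrak n$.

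This subgroup is also unipotent on $\mathfrak g/\mathfrak n$, which embeds equivariantly in $\operatorname{Der}(\mathfrak n)/\operatorname{ad}\mathfrak n$ by Lemma 6. It preserves the Killing form of $\mathfrak g$, which is definite on $\mathfrak g/\mathfrak n$. So it acts trivially there. Finally, $AMA^{-1}\subset M$ gives $AUA^{-1}=U$. ∎

Put $M_1=M\cap U$. This is a normal subgroup of finite index in $M$, and $AM_1A^{-1}\subset M_1$.

## 5. Algebraization

Let $\mathbb K$ be the field of quotients $s_1/s_0$ of entire functions satisfying $|s_i|\le Ce^{mu}$ for some common $C,m>0$.

For a holomorphic map $\psi:\mathbb C^k\to Y$ with Zariski dense image, write $\mathbb C(\psi)=\psi^*\mathbb C(Y)$. If $\psi$ pulls a Green current back to $cS$ with $c>0$, then lifting to the cone as in Lemma 1 shows that $\mathbb C(\psi)\subset\mathbb K$.

**Proposition 11.** *Partition $\mathcal D$ into finitely many classes. Let $\mathbb F$ be the field of those $h\in\mathbb K$ for which $h\circ\delta$ depends only on the class of $\delta$. Then $\mathbb F$ is a finite extension of $\mathbb C(\varphi)$.*

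*Proof.* We compare two estimates for divisors.

*Lower bound.* Let $B'\Subset B$ correspond to $V'$, with a coordinate $x$ identifying it with the unit ball. By [BT], there is a continuous plurisubharmonic function $v\ge u$ on $B'$ with the same boundary values as $u$ and with $(dd^cv)^k=0$. Since $S^k(B')>0$, we have $v\neq u$.

For small $\varepsilon>0$, the function $v_\varepsilon=v+\varepsilon(|x|^2-2)$ exceeds $u$ exactly on a nonempty open set $O\Subset B'$. For a nonzero holomorphic function $s$ on $B$, Stokes' theorem gives
$$\int_{B'}[\operatorname{div}s]\wedge S^{k-1}=\int_{B'}[\operatorname{div}s]\wedge(dd^c\max(u,v_\varepsilon))^{k-1}\ge\varepsilon^{k-1}\int_O[\operatorname{div}s]\wedge(dd^c|x|^2)^{k-1}.$$
Fix a nonempty open set $O_1\Subset O$. By Lelong's inequality there is $c_1>0$, independent of $s$, such that
$$\int_B[\operatorname{div}s]\wedge S^{k-1}\ge c_1\operatorname{ord}_{x_0}s\qquad(x_0\in O_1).\tag{4}$$

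*Upper bound.* Let $s\ne0$ be entire with $|s|\le Ce^{mu}$. The functions
$$\chi_n=u+\frac1{md^n}(\log|s|-mu)\circ\Lambda^n$$
satisfy $dd^c\chi_n=(md^n)^{-1}(\Lambda^n)^*[\operatorname{div}s]$. Also $\chi_n(\Lambda^{-n}z)\to u(0)$ when $s(z)\neq0$.

For large $n$, the $\chi_n$ therefore belong to the family of plurisubharmonic functions $\chi$ on $\mathbb C^k$ with $\chi\le u+1$ and $\sup_B\chi\ge u(0)-1$. This family is bounded in $L^1_{\rm loc}$. The Chern–Levine–Nirenberg inequality bounds $\int_Bdd^c\chi\wedge S^{k-1}$ on it by a constant $C_1$, independent of $s$ and $m$. Hence, for large $n$,
$$\int_{\Lambda^nB}[\operatorname{div}s]\wedge S^{k-1}\le C_1md^{kn}.\tag{5}$$

*The auxiliary function.* Let $I$ be the number of classes. Take $h=s_1/s_0\in\mathbb F$ with $|s_i|\le Ce^{mu}$, and suppose that $1,h,\dots,h^{q-1}$ are linearly independent over $\mathbb C(\varphi)$. Choose $x_0\in O_1$ at which the finitely many functions $h\circ\delta$ are holomorphic. Choose a linear form $\ell$ not vanishing at $\varphi(x_0)$. Consider
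$$Q=\sum_{i<q}\frac{P_i}{\ell^r}(\varphi)\,h^i,$$
where the $P_i$ are forms of degree $r$ on $X$.

These functions form a space of dimension at least $qr^k/k!$. Requiring every $Q\circ\delta$ to vanish to order $l$ at $x_0$ imposes at most $I(l+k)^k/k!$ linear conditions. So, for large $r$, some $Q\ne0$ satisfies these conditions with $l\ge(q/I)^{1/k}r-k-2$.

Let $\hat\varphi$ be a lift of $\varphi$ with $\mathcal G\circ\hat\varphi=u$. The function $s=Q\,\ell(\hat\varphi)^rs_0^q$ is entire and satisfies $|s|\le C'e^{(r+qm)u}$. Each $s\circ\delta$ vanishes to order at least $l$ at $x_0$. The sets $\delta(B)$ are disjoint, so (1), (4) and (5) give
$$c_0c_1l\le C_1(r+qm).$$
Letting $r\to\infty$ yields $q\le I(C_1/c_0c_1)^k$. All elements of $\mathbb F$ are thus algebraic of bounded degree over $\mathbb C(\varphi)$. The primitive element theorem finishes the proof. ∎

**Lemma 12.** *Let $g$ be an endomorphism of $X$ polarized by $L$, with Green current $T$. Let $\psi\in\mathcal E$ satisfy $g\psi=\psi\Lambda'$ for an automorphism $\Lambda'$ of $\mathbb C^k$. Let $\mathbb F$ be a field of meromorphic functions on $\mathbb C^k$ that is finite over $\mathbb C(\psi)$ and stable under $\Lambda'^*$. Let $\pi:\tilde X\to X$ be the normalization of $X$ in $\mathbb F$.*

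*Then every invertible entire similarity $\Theta$ with $\Theta^*S=cS$ and $\Theta^*\mathbb F\subset\mathbb F$ induces a finite endomorphism $\tilde\Theta$ of $\tilde X$. It multiplies $\pi^*T$ and the numerical class of $\pi^*L$ by $c$.*

*Proof.* Since $\pi$ is finite, the tautological lift $\tilde\psi:\mathbb C^k\to\tilde X$ is holomorphic, and $\Lambda'$ induces a polarized endomorphism $\tilde g$ lifting $g$.

Let $O$ be the image of the set where $\tilde\psi$ is locally biholomorphic. It is open and has positive equilibrium measure. By equidistribution, a point outside a countable union of proper subvarieties has an unramified $\tilde g^n$-preimage in $O$. It then belongs to $O$, because $\tilde g^n\tilde\psi=\tilde\psi\Lambda'^n$. So the complement of $O$ is pluripolar.

The map $\Theta$ induces a dominant rational self-map $\tilde\Theta$ with $\tilde\Theta\tilde\psi=\tilde\psi\Theta$. Let $q_1,q_2$ be the projections from its graph. The identity $q_2^*\pi^*T=c\,q_1^*\pi^*T$ holds outside a closed pluripolar set. The potentials are continuous, so it holds everywhere on a resolution of the graph. Hence $q_2^*\pi^*L\equiv c\,q_1^*\pi^*L$.

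A curve in the graph contracted by one projection would therefore be contracted by both, which is impossible. So both projections are finite, and $q_1$ is an isomorphism by normality. ∎

## 6. Proofs of Theorem C and Corollary D

**Proposition 13.** *If $\mathfrak n\ne0$, then $f$ is exceptional.*

*Proof.* Let $\mathfrak z$ be the space of $U$-fixed vectors in the centre of $\mathfrak n$. By Lemma 10 it is nonzero, and it is invariant under $A$ and $M$. Partition $\mathcal D$ according to $a_\delta\bmod M_1$, and let $\mathbb F$ be the field of Proposition 11.

The field $\mathbb F$ is stable under $\Lambda^*$, since $h\Lambda\delta=h(\Lambda\delta\Lambda^{-1})\Lambda$ near $0$. It is also stable under $\exp\mathfrak z$. Indeed, for $\eta\in\mathfrak z$ and small $t$, we have
$$he^{t\eta}\delta=h\delta e^{ta_\delta\eta}\quad\text{near }0.$$
The right side depends only on the class of $\delta$. By analytic continuation, so does the left side, for all $t$.

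Lemma 12 gives a cover $\tilde X$, a lift $\tilde f$, and a nontrivial action of $\exp\mathfrak z$ by automorphisms preserving $\pi^*T$. It satisfies $\tilde f e^\eta=e^{A\eta}\tilde f$.

The automorphisms preserving $\pi^*T$ form a compact Lie group, by Lemma 1 applied in charts of a resolution of $\tilde X$. The homomorphism from $\exp\mathfrak z$ to this group has closed graph, so it is continuous. The closure of its image is the required torus. ∎

*Proof of Theorem C.* Make the construction of §2 with $V\subset\Omega$. By Proposition 13, $N$ is trivial. By Lemma 1, the family
$$\mathcal F=\{h:B\to Y\text{ holomorphic}: h^*T_g=c'S\text{ for some }c'\in[c,ce]\}$$
is compact. We show that it is finite.

Let $h_j\to h$ in $\mathcal F$. The map $h$ is locally biholomorphic at some model point $\gamma(0)$. The similarities $\sigma_j=\gamma^{-1}h^{-1}h_j\gamma$ tend to the identity. By Proposition 8 they are weight-zero automorphisms for large $j$, so they tend to the identity on all of $\mathbb C^k$.

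Applying Proposition 8 at any other model point $z$ gives $\sigma_j(z)=z$ for large $j$. Finitely many model points determine a weight-zero map. Hence $h_j=h$ for large $j$, and $\mathcal F$ is finite.

Choose $m(n)$ with $1\le e^{m(n)}d^{-n}<e$. The renormalized maps
$$h_n=g^{m(n)}\circ\sigma\circ\varphi\circ\Lambda^{-n}$$
belong to $\mathcal F$. So $h_n=h_{n+a}$ for some $n$ and some $a\ge1$. With $b=m(n+a)-m(n)$, this gives $h_n=g^bh_n\Lambda^{-a}$ and $d^a=e^b$. The functional equation extends $h_n$ to a holomorphic map $\psi:\mathbb C^k\to Y$ with $g^b\psi=\psi\Lambda^a$ and $\psi^*T_g=c'S$.

All the maps $\psi\delta$, $\delta\in\mathcal D$, belong to the finite set $\mathcal F$. By Proposition 11, $\mathbb C(\psi)$ is algebraic over $\mathbb C(\varphi)$. So the Zariski closure $Z'$ of $(\varphi,\psi)(\mathbb C^k)$ has dimension $k$. It is invariant under $(f^a,g^b)$.

The algebraic set $(f^n,g^{m(n)})^{-1}(Z')$ has dimension $k$ and is mapped into itself by $(f^a,g^b)$. One of its components contains an open part of the graph of $\sigma$, and hence the whole graph. This component is preperiodic. ∎

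*Sharpness.* If $f$ is exceptional, the local branches of $\pi t\pi^{-1}$, for $t\in\mathbb T$, preserve $T$. If such a branch satisfies the conclusion of Theorem C, then $t$ maps the countable, Zariski dense set $\operatorname{Prep}(\tilde f)$ into itself. Finitely many points of that set determine an element of $\mathbb T$. So the conclusion fails for all but countably many $t$.

If $f$ and $g$ are polarized by the same line bundle, then $\mu_f=\mu_g$ implies $T_f=T_g$. This is uniqueness for the complex Monge–Ampère equation in a big class [BEGZ, Theorem A], applied on a resolution.

*Proof of Corollary D.* For (1)⇒(3), apply Theorem C to $\sigma=\mathrm{id}$. For (3)⇒(2), note that the finitely many forward images of $\Delta$ are finite over both factors. The implication (2)⇒(1) is in [YZ].

If $f$ and $g$ commute, then $T_f=T_g$. Run the preceding proof with $\sigma=\mathrm{id}$. Then $\psi=g^{m(n)}\varphi\Lambda^{-n}$, so $f^a\psi=\psi\Lambda^a=g^b\psi$. Hence $f^a=g^b$. ∎

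## 7. Proof of Theorem A

Assume (2). The periodic points of $\tilde\Psi$ are Zariski dense in its invariant subvariety [F1]. They are $\tilde F$-preperiodic, because $\tilde F$ preserves each finite set $\operatorname{Fix}(\tilde\Psi^r)$. Projecting to $F^n(\Delta)$ and pulling back to $\Delta$ gives (1). Likewise, (1) holds if $\Delta$ is preperiodic.

Now assume (1). By [YZ] and the uniqueness statement above, $\operatorname{Prep}(f)=\operatorname{Prep}(g)$ and $T_f=T_g$. Replace $F$ by an iterate and make the construction of §2 for $f$.

### Step 1. The two maps differ by an element of $K^0$

The renormalized maps $\psi_n=g^n\varphi\Lambda^{-n}$ lie in $\mathcal E$. Their values $\psi_n(0)=g^n(p)$ form a finite set. By compactness and Lemma 9(a), we have $\psi_{n+m}=\psi_n\kappa$ for some $n$, some $m\ge1$ and some $\kappa\in K^0$. With $\psi=\psi_n$, this reads
$$g^m\psi=\psi\kappa\Lambda^m.\tag{6}$$
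The Zariski closure of $(\varphi,\psi)(\mathbb C^k)$ is $F^n(\Delta)$.

If $f$ is not exceptional, then $K^0$ is trivial by Proposition 13 and Lemma 6. Then $F^{n+m}(\Delta)=F^n(\Delta)$. This proves the last assertion of the theorem.

### Step 2. A rational structure

Let $K_{\rm alg}\subset K^0$ be the subgroup preserving the algebraic closure of $\mathbb C(\varphi)$ in the field of meromorphic functions on $\mathbb C^k$. All the fields $\mathbb C(\psi_i)$ have this same algebraic closure. So $\kappa\in K_{\rm alg}$, and $\Lambda$ normalizes $K_{\rm alg}$. Let $H$ be the closure of $K_{\rm alg}$.

For $\tau\in G^0$, let $C_\tau$ be the Zariski closure of $(\varphi,\varphi\tau)(\mathbb C^k)$. By (3), $C_{a(\tau)}=C_\tau$ for all $a\in M$. If $\rho\in K_{\rm alg}$, then $C_\rho$ is generically finite over the first factor. So there are only finitely many maps $\varphi\circ a(\rho)$, $a\in M$. For $a\in M_1$ we have $a(\rho)\in N\rho$. Therefore
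$$\text{the $M_1$-orbit of }\Gamma\rho\text{ in }\Gamma\backslash N\rho\text{ is finite}\qquad(\rho\in K_{\rm alg}).\tag{7}$$

Every $a\in U$ maps $\mathfrak k$ to $\operatorname{Ad}(\nu)\mathfrak k$ for some $\nu\in N$. This holds on $M_1$ by the conjugacy of maximal compact subgroups. It extends to $U$ because orbits of unipotent groups on affine spaces are Zariski closed. Then $\operatorname{Ad}(\nu)^{-1}a$ fixes $\mathfrak k$ pointwise, so $a$ integrates to $G^0$.

Thus $U$ acts on $G^0$, trivially modulo $N$. Let $\bar U$ and $\bar M_1$ be the images of $U$ and $M_1$ in $\operatorname{Aut}(NH^0)$.

The group $\bar M_1$ is discrete. To see this, note that the stabilizers in $\bar U$ of elements of $NH^0$ are algebraic subgroups. So finitely many elements of $\Gamma\cup(K_{\rm alg}\cap H^0)$ have trivial common stabilizer. Each of them has a discrete $M_1$-orbit, by the discreteness of $\Gamma$ and by (7).

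Being discrete and Zariski dense, $\bar M_1$ is a lattice in $\bar U$. Hence
$$\Pi=\Gamma\rtimes\bar M_1$$
is a lattice in the simply connected nilpotent group $N\rtimes\bar U$. It defines a $\mathbb Q$-structure on the Lie algebra $\mathfrak u$ of that group.

Both $H^0$ and $\Lambda$ act on $N\rtimes\bar U$ by conjugation, and $\Lambda\Pi\Lambda^{-1}\subset\Pi$. The action of $H^0$ has finite kernel.

Each $\rho\in K_{\rm alg}\cap H^0$ acts rationally on $\mathfrak u$. Indeed, by (7),
$$\rho a\rho^{-1}=\rho\,a(\rho)^{-1}a\in\Pi$$
for all $a$ in a finite-index subgroup of $\bar M_1$. Since $\Gamma\subset\mathcal D$, the group $M_1$ contains the conjugations by elements of $\Gamma$. So (7) also shows that $\rho$ conjugates a finite-index subgroup of $\Gamma$ into $\Gamma$.

### Step 3. A similarity commuting with both maps

Let $\mathbf H$ be the Zariski closure of the image of $H^0$ in $\mathrm{GL}(\mathfrak u_{\mathbb C})$. It is connected and reductive. By Step 2 it is defined over $\mathbb Q$, and it is normalized by the rational matrix $\operatorname{Ad}\Lambda$.

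The product of a reductive linear group with its centralizer has finite index in its normalizer. So for some $j\ge1$,
$$\operatorname{Ad}\Lambda^j=hh',\qquad h\in[\mathbf H,\mathbf H],\quad h'\text{ centralizing }\mathbf H.$$
The element $h$ is unique up to the finite centre of $[\mathbf H,\mathbf H]$. Its Galois conjugates therefore differ from it by central elements. After replacing $j$ by a multiple, $h$ is rational. In particular it is real, so $h=\operatorname{Ad}\kappa_0$ for some $\kappa_0\in[H^0,H^0]$. Put
$$\Lambda_1=\Lambda^j,\qquad\Psi=\kappa_0^{-1}\Lambda_1.$$
Then $\Psi$ commutes with $H^0$, and hence with $\Lambda_1=\kappa_0\Psi$.

The group $H/H^0$ is finite. After replacing $(j,\kappa_0)$ by $(ij,\kappa_0^i)$ for a suitable $i$, we may assume that $m$ divides $j$ and that
$$\Lambda_2:=(\kappa\Lambda^m)^{j/m}\in H^0\Lambda_1.$$
So $\Psi$ also commutes with $\Lambda_2$. Using (6), we have
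$$f^j\varphi=\varphi\Lambda_1,\qquad g^j\psi=\psi\Lambda_2,\qquad\Psi^*S=d^jS.$$

Every eigenvalue $\lambda$ of $\operatorname{Ad}\Psi$ on $\mathfrak u_{\mathbb C}$ is an algebraic integer. Indeed, $[\mathbf H,\mathbf H]$ acts with determinant one on the generalized eigenspace of $\lambda$. So a power of $\lambda$ is a product of eigenvalues of $\operatorname{Ad}\Lambda_1$, which maps a lattice into itself.

Hence the rational matrix $\operatorname{Ad}\Psi$ maps some lattice $\mathfrak l\subset\mathfrak u_{\mathbb Q}$ into itself. For a sufficiently divisible integer $q$, the set $\Pi'=\exp(q\mathfrak l)$ is a finite-index subgroup of $\Pi$, and
$$\Psi\Pi'\Psi^{-1}\subset\Pi'.$$

### Step 4. The covers

Let $M_2\subset M_1$ be the preimage of $\Pi'\cap\bar M_1$. It has finite index in $M$. We claim that, for every $i\ge0$, the map $\varphi\Psi^i\delta$ depends only on the coset $a_\delta M_2$.

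For $a\in M$, write $a^{(i)}=A^{ij}aA^{-ij}\in M$. By (3), near $0$,
$$\varphi\Psi^i\delta=\varphi\kappa_0^{-i}(\Lambda_1^i\delta\Lambda_1^{-i})\Lambda_1^i=\varphi\circ a_\delta^{(i)}(\kappa_0^{-i})\circ\Lambda_1^i.$$
For $b\in M_2$, a computation in $NH^0\rtimes\bar U$ gives
$$b^{(i)}(\kappa_0^{-i})\,\kappa_0^{i}=(\Lambda_1^ib\Lambda_1^{-i})(\Psi^ib^{-1}\Psi^{-i})\in\Pi\cap N=\Gamma.$$
So replacing $a_\delta$ by $a_\delta b$ multiplies $a_\delta^{(i)}(\kappa_0^{-i})$ on the left by an element of $\Gamma$. This proves the claim.

By Proposition 11, the field $\mathbb F_1$ generated by all $\mathbb C(\varphi\Psi^i)$, $i\ge0$, is finite over $\mathbb C(\varphi)$. It is stable under $\Lambda_1^*$ and $\Psi^*$.

Let $\mathbb F_2$ be generated by all $\mathbb C(\psi\Psi^i)$, $i\geq0$. It is stable under $\Lambda_2^*$ and $\Psi^*$. For $lj\ge n$ we have $\psi\Lambda_1^l=g^nf^{lj-n}\varphi$, so $(\Lambda_1^l)^*$ embeds $\mathbb F_2$ in $\mathbb F_1$. Thus $\mathbb F_2$ is finitely generated of transcendence degree $k$, and so it is finite over $\mathbb C(\psi)$.

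Lemma 12 now gives finite covers $X_1,X_2$ of $X$. The pairs $(\Lambda_1,\Lambda_2)$ and $(\Psi,\Psi)$ induce commuting endomorphisms $\tilde F$ and $\tilde\Psi$ of $X_1\times X_2$, and $\tilde F$ lifts $F^j$. The map $\tilde\Psi$ multiplies an ample numerical class by $d^j$, so it is polarized [NZ, Lemma 2.3].

The Zariski closure of $(\tilde\varphi,\tilde\psi)(\mathbb C^k)$ is $\tilde\Psi$-invariant and maps onto $F^n(\Delta)$. This proves (2). ∎

## 8. Proof of Theorem B

We twist an example on an abelian variety, of the kind found in [GTZ], by a point of order two.

### The construction

Let $\zeta=e^{2\pi i/3}$ and $E=\mathbb C/\mathbb Z[\zeta]$. Consider the endomorphisms
$$\alpha=\begin{pmatrix}1-\zeta&1\\-1&1-\zeta^2\end{pmatrix},\qquad\beta=\begin{pmatrix}-\zeta^2&\sqrt{-3}\\ \sqrt{-3}&-\zeta\end{pmatrix}$$
of $E^2$. They satisfy $\bar\alpha^{\,t}\alpha=\bar\beta^{\,t}\beta=4I$. Both are congruent to $\left(\begin{smallmatrix}\zeta^2&1\\1&\zeta\end{smallmatrix}\right)$ modulo $2$, so both fix the point $c=(1/2,\zeta/2)$ of order two.

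Their characteristic polynomials are $x^2-3x+4$ and $x^2-x+4$. In neither case is the ratio of the roots a root of unity, since $9/4$ and $1/4$ are not algebraic integers. So, for every $n\ge1$, the eigenvalues of $\alpha^n$ generate $\mathbb Q(\sqrt{-7})$ and those of $\beta^n$ generate $\mathbb Q(\sqrt{-15})$. This has two consequences.

- The matrices $\alpha^n$ and $\beta^n$ have no common eigenvalue.
- Their centralizers in $M_2(\mathbb Q(\zeta))$ are the distinct quadratic extensions $\mathbb Q(\zeta)[\alpha]$ and $\mathbb Q(\zeta)[\beta]$. These meet only in the scalars.

Let $b(z)=z+1/z$. This map is odd. It has a parabolic fixed point, so no iterate of it is a power, Chebyshev or Lattès map. By Ritt's theorem [Ri], a rational map of degree at least two that commutes with an iterate of $b$ has a common iterate with $b$.

Let $X$ be the quotient of $\mathbb P^1\times E^2$ by the free involution
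$$(z,v)\mapsto(-z,v+c).$$
The maps $(b^2,\alpha)$ and $(b^2,\beta)$ commute with this involution. They descend to endomorphisms $f$ and $g$ of the smooth threefold $X$.

Let $\theta$ be a symmetric line bundle giving the product polarization of $E^2$. A power of $\mathcal O(1)\boxtimes\theta$ descends to $X$, and a further power polarizes both $f$ and $g$ with degree $4$. Both sets of preperiodic points equal the image of $\operatorname{Prep}(b)\times(E^2)_{\rm tors}$.

Fix $i\ge0$ and put $Z=F^i(\Delta)$. We show that $Z$ is not special.

### The orbit closure

Let $W\subset X\times X$ be the hypersurface of points $([z,v],[z,v'])$. We claim that the $F^n$-orbit of $Z$ is Zariski dense in $W$, for every $n\ge1$.

It suffices to show that the abelian subvarieties $\{(\alpha^{i+nl}v,\beta^{i+nl}v)\}$, $l\ge0$, have Zariski dense union in $E^4$. By Raynaud's theorem [Ray], the components of the closure of this union are abelian subvarieties. Some component of maximal dimension is periodic under $(\alpha,\beta)$, and it surjects onto both factors $E^2$. Equal powers of $\alpha$ and $\beta$ have no common eigenvalue, so this component is $E^4$.

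The claim follows. In particular, $Z$ is not preperiodic.

### There is no commuting endomorphism

Suppose that $Z\subset Y=F^n(Y)$ is preperiodic under a polarized endomorphism $\Psi$ of $Y$ commuting with $F^n$. Then $Y=W$ or $Y=X\times X$. The normalization of $W$ is the quotient of $\mathbb P^1\times E^4$ by $(z,v,v')\mapsto(-z,v+c,v'+c)$.

In both cases, the normalization of $Y$ has the form
$$((\mathbb P^1)^r\times\mathbb C^4)/\mathcal L,\qquad r\in\{1,2\}.$$
Here $\mathcal L$ is a lattice commensurable with $\mathbb Z[\zeta]^4$. It acts on $\mathbb C^4$ by translations and on each $\mathbb P^1$ through a nontrivial character $\mathcal L\to\{\pm1\}$. Let $\chi$ be the character for the first factor.

We replace $\Psi$ by iterates freely, and write $q$ for its polarization degree. It lifts to the universal cover of the normalization as
$$(z,v)\mapsto(R_v(z),Pv+v_0),\qquad P\in\mathrm{GL}_4(\mathbb Q(\zeta)).$$
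After squaring $\Psi$, the map $R_v$ acts separately on each $\mathbb P^1$, with degree $q$. It depends holomorphically and periodically on $v$. The space of rational maps of degree $q$ is affine, so $R_v$ does not depend on $v$. Let $R$ be its first component. Equivariance gives
$$R(\chi(l)z)=\chi(Pl)R(z)\qquad(l\in\mathcal L).\tag{8}$$

Since $P$ commutes with $(\alpha^n,\beta^n)$, we have $P=(P_1,P_2)$ with $P_1\in\mathbb Q(\zeta)[\alpha]$ and $P_2\in\mathbb Q(\zeta)[\beta]$. Since $Z$ is $\Psi$-preperiodic, we may assume that $P$ preserves the subspace $\{(\alpha^iv,\beta^iv)\}$. Then $P_1=P_2$, so $P$ is a scalar $m$. It lies in $\mathbb Z[\zeta]$ because $P\mathcal L\subset\mathcal L$. Comparing topological degrees gives $q^{r+4}=q^r|m|^8$, so $|m|^2=q$.

The lifts of $\Psi$ and $F^n$ commute up to an element of $\mathcal L$. Hence $R\circ b^{2n}=\pm b^{2n}\circ R$. As $b$ is odd, $R$ commutes with $b^{4n}$. By Ritt's theorem, we may assume that $R$ is an iterate of $b$.

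Then $|m|^2=q$ is a power of $2$. The prime $2$ is inert in $\mathbb Z[\zeta]$, so $m$ is a unit times a power of $2$. After replacing $\Psi$ by $\Psi^6$, it is an even integer.

Now (8) gives $R(-z)=R(z)$. But $R$ is an iterate of $b$, so it is odd and nonconstant. This contradiction proves Theorem B. ∎

The same proof shows that the lift of $Z$ to the smooth normalization of $W$ is a non-special subvariety with Zariski dense orbit. So the failure of the conjecture does not depend on which intermediate subvarieties $Y$ are allowed.
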